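\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Loss of symmetry at a Navier--Stokes singularity]{The Besov space $\mathbf B_\infty^{-1,\infty}$ and the loss of symmetry at a singularity of the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} Let $u\in C([0,T^*[;L^n(\R^n)^n)$, $n\ge3$, be a maximal solution of the Navier--Stokes equations with $T^*<\infty$. We show that $u(t)$ cannot stay close in $\B_\infty^{-1,\infty}$ to the symmetric fields of any given size. The symmetries are compact groups with orbits of codimension two, either without swirl or with spherical orbits and arbitrary swirl. For $n=3$, every one-parameter group of rigid motions is allowed. In particular, the $\B_\infty^{-1,\infty}$ norm of a symmetric solution is unbounded near a singular time, in every dimension. For the groups without swirl we deduce global regularity for all invariant data in $L^n$.

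\section{Introduction and statement of the results}

Throughout, $n\ge3$, and bold letters denote spaces of vector fields. We write $\B$ for $\B_\infty^{-1,\infty}(\R^n)$, with the norm
\[
\|f\|_{\B}=\sup_{0<s\le1}\sqrt s\,\|e^{s\Delta}f\|_\infty .
\]
The homogeneous space $\dot\B$ is defined by the supremum over all $s>0$, and $\tilde\B$ is the closure of the Schwartz class in $\B$. Rigid motions act on vector fields by push-forward.

Given a divergence-free $u_0\in\mathbf L^n$, let $u\in C([0,T^*[;\mathbf L^n)$ be the maximal solution of
\begin{equation}\tag{NSI}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\mathbb P\nabla\cdot(u\otimes u)(s)\,ds .
\end{equation}
It is smooth and bounded on compact subintervals of $]0,T^*[$. If $T^*<\infty$, then $\|u(t)\|_\infty$ is unbounded as $t\to T^*$ (\cite{Kat}, \cite{Lem}, \cite{May}). Blow-up with a smooth force has been announced in \cite{OAI}; without a force the question is open.

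Suppose that $T^*<\infty$. R.~May \cite{May} proved that $\limsup_{t\to T^*}\|u(t)-\psi\|_\B\ge\varepsilon_*(n)$ for every $\psi\in\tilde\B$; see also \cite{CS}. Smaller critical norms are known to be unbounded: that of $\mathbf L^n$ (\cite{ESS}, \cite{DD}) and, for $n=3$, those of the non-endpoint Besov spaces \cite{GKP}. It is not known whether $\|u(t)\|_\B$ must be unbounded. For axisymmetric flows in $\R^3$, G.~Seregin and D.~Zhou \cite{SZ} excluded blow-up under a bound in $\dot\B$, after earlier work under stronger bounds (\cite{CSTY}, \cite{KNSS}, \cite{LZ}). A different criterion, for asymptotically axisymmetric flows, is given in \cite{CIV}.

These results on symmetric flows rely on the three-dimensional theory, in which $\omega/r$ obeys a maximum principle when there is no swirl. In $\R^n$ the transported quantity is $\omega/r^{n-2}$. It is unbounded in general \cite{MT}, and for $n\ge4$ viscosity adds the amplifying potential $2(n-2)(n-3)/r^2$ to its equation. We give an argument that works in every dimension and needs no axis.

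We call a compact group $G\subset O(n)$ \emph{admissible} if it is of one of the following types.
\begin{itemize}
\item[(I)] Its principal orbits have codimension two, and the stabilizer of a point on such an orbit fixes only a plane. Invariant fields then have no swirl. Examples are $O(n-1)$, $O(p)\times O(q)$ with $p,q\ge2$, $O(2)\times O(m)$ on $2\times m$ matrices ($m\geq3$), $SO(3)$ on traceless symmetric matrices, and the adjoint actions of $SU(3)$, $Sp(2)$ and $G_2$.
\item[(II)] $\R^n=\R^p\times\R^q$ with $p\ge2$, and $G\subset O(p)\times O(q)$. Either $q\ge2$ and $G$ is transitive on $S^{p-1}\times S^{q-1}$, or $q=1$ and $G\subset O(p)\times\{1\}$ is transitive on $S^{p-1}$. Swirl is allowed. Examples are $SO(2)$ on $\R^3$, $SO(2)\times SO(n-2)$ for $n\geq4$, $U(k)$ on $\mathbb C^k\times\R$ and $Sp(k)$ on $\mathbb H^k\times\R$.
\end{itemize}
The letter $\cS$ denotes either of the following sets:
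\begin{itemize}
\item for a fixed admissible $G$, the fields invariant under $gGg^{-1}$ for some rigid motion $g$;
\item for $n=3$, the fields invariant under some nontrivial one-parameter group of rigid motions (translations, rotations or screw motions).
\end{itemize}

\begin{theorem}\label{T1}
For every $M\ge0$ there is $\varepsilon>0$, depending only on $\cS$ and $M$, such that, if $T^*<\infty$ and $\psi\in\tilde\B$, then
\[
\limsup_{t\to T^*}\ \inf\big\{\|u(t)-\psi-f\|_\B:\ f\in\cS,\ \|f\|_\B\le M\big\}\ge\varepsilon .
\]
\end{theorem}

\begin{remark}
No symmetry is assumed of $u$, and the centre and axes of $f$ may depend on $t$ in any way. The case $M=0$ is the theorem of \cite{May}.
\end{remark}

\begin{corollary}\label{C1}
If $T^*<\infty$ and $\operatorname{dist}_\B(u(t),\cS)\to0$ as $t\to T^*$, then $\limsup_{t\to T^*}\|u(t)\|_\B=\infty$. The hypothesis on the distance holds whenever $u_0$ is invariant under an admissible group.
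\end{corollary}

\begin{proof}
Otherwise Theorem \ref{T1} fails for $\psi=0$ and $M=1+\limsup\|u(t)\|_\B$. The invariance of $u_0$ is preserved by uniqueness.
\end{proof}

Theorem \ref{T1} rests on the following Liouville theorem.

\begin{theorem}\label{T2}
Let $U$ be a bounded mild solution on $\R^n\times]-\infty,0]$ with $\sup_t\|U(t)\|_{\dot\B}<\infty$. If $U(t_0)\in\cS$ for one time $t_0$, then $U=0$.
\end{theorem}

Without swirl, the endpoint norm can be bounded a priori, and the criterion becomes unconditional.

\begin{theorem}\label{T3}
If $u_0\in\mathbf L^n$ is divergence-free and invariant under a group of type \textup{(I)}, then $T^*=\infty$.
\end{theorem}

For $n=3$ this goes back to \cite{Lad} and \cite{UY}. Theorem \ref{T3} also covers flows without an axis, such as the bi-rotational flows, whose inviscid version is studied in \cite{EL}.

\begin{remark}
We do not settle the endpoint problem for general solutions. Nor do we treat flows with swirl for irreducible actions such as that of $U(2)\times U(m)$ on complex $2\times m$ matrices. Orbits of codimension three would include the general problem in $\R^3$.
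\end{remark}

The proof uses the decay of the $L^1$ norm of the scalar vorticity, known for axisymmetric flows in $\R^3$ \cite{GS}. We regard the vorticity that is destroyed as a measure $\nu$. Each point where the flow is active costs a fixed amount of $\nu$, so $\nu$ controls a weak $L^4$ norm. The local balance of vorticity is only cubic, and this forces $\nu$ to be finite. A similar sublinear estimate appears for the energy in \cite{SZ}. The rescaling scheme and the treatment of the swirl are adapted from \cite{KNSS}.

We now collect the preliminary results. Put $Q_R(x,t)=\bar B(x,R)\times[t-R^2,t]$ and $Q_R=Q_R(0,0)$. Given a radial $\theta\in C_c^\infty$ with $\int\theta=1$, set
\[
\theta_\rho=\rho^{-n}\theta(\cdot/\rho),\qquad [f]_R=\sup_{0<\rho\le R}\rho\,\|\theta_\rho*f\|_\infty .
\]
Then $[f]_1\le C\|f\|_\B$ and $[f]_\infty\le C\|f\|_{\dot\B}$. Let $\cA$ be the class of bounded mild solutions on $\R^n\times]-\infty,0]$ such that $\sup_t[U(t)]_\infty<\infty$ for some such $\theta$. We shall prove Theorem \ref{T2} for all $U\in\cA$.

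Elements of $\cA$ are smooth, with bounded derivatives \cite[\S4]{KNSS}. Bounded mild solutions can be continued for a short time, are determined by their data, and are real analytic in $t$ \cite{DZ}. Two facts follow for $U\in\cA$.
\begin{itemize}
\item[(F1)] If a rigid motion preserves $U(t_0)$, it preserves $U(t)$ for all $t$.
\item[(F2)] If $U(t_0)$ is irrotational, then $U=0$. Indeed $U(t_0)$ is harmonic and bounded, hence constant, and $[U(t_0)]_\infty<\infty$ makes it zero.
\end{itemize}
We also use the following theorem \cite[Theorem 5.1]{KNSS}.
\begin{itemize}
\item[(F3)] A bounded weak solution on $\R^2\times]-\infty,0[$ is independent of $x$.
\end{itemize}

\begin{lemma}\label{Lcomp}
Let $u_k$ be smooth solutions on $\R^n\times[-k^2,0]$ with $|u_k|\le2$ on $Q_k$ and $[u_k(t)]_k\le M$. Then a subsequence converges to some $U\in\cA$, together with all spatial derivatives, uniformly on compact subsets of $\R^n\times]-\infty,0]$.
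\end{lemma}

\begin{proof}
The vorticity $\Omega_{ij}=\partial_iu_j-\partial_ju_i$ satisfies
\[
(\partial_t-\Delta)\Omega=-\operatorname{curl}\dv(u\otimes u),\qquad\Delta u=\dv\Omega .
\]
Serrin's argument \cite{Ser} alternates local parabolic and elliptic $L^s$ estimates for these equations, and works in any dimension. It bounds the spatial derivatives of $u_k$ on compact sets, and hence also those of $\partial_t\Omega_k$.

As $\theta$ is radial, $\delta_0-\theta_\rho=\Delta E_\rho$ with $E_\rho\in L^1$ compactly supported. Thus $u_k=\theta_\rho*u_k+E_\rho*\dv\Omega_k$. On a compact set and for large $k$, this gives
\[
|u_k(x,t)-u_k(x,s)|\le 2M/\rho+C_\rho|t-s| .
\]
By Ascoli's theorem, a subsequence converges to a bounded continuous weak solution $U$ with $[U(t)]_\infty\le M$.

Fix an initial time $t_1$. The difference of the two sides of (NSI) for $U$ is bounded, divergence-free and irrotational, so it depends only on $t$. The convolution of each term with $\theta_\rho$ tends to $0$ as $\rho\to\infty$. So the difference vanishes and $U$ is mild.
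\end{proof}

For $U\in\cA$, let
\[
\Lambda=\Lambda_U=|U|+|\nabla U|^{1/2}+|\nabla^2U|^{1/3}.
\]
This is a bounded function that scales like $U$. The next lemma is a form of the doubling lemma of \cite{PQS}.

\begin{lemma}\label{Lzoom}
Let $U\in\cA$, and let $P_k$ be points with $\Lambda(P_k)>0$. There are points $P_k'=(x_k,t_k)$ such that, with $\lambda_k=1/\Lambda(P_k')$,
\[
\Lambda(P_k')\ge\Lambda(P_k),\qquad Q_{k\lambda_k}(P_k')\subset Q_{2k/\Lambda(P_k)}(P_k),\qquad \Lambda\le2/\lambda_k\ \text{ on }Q_{k\lambda_k}(P_k').
\]
For any such points, a subsequence of $U_k=\lambda_kU(x_k+\lambda_kx,t_k+\lambda_k^2t)$ converges as in Lemma \ref{Lcomp} to a nonzero $V\in\cA$.
\end{lemma}

\begin{proof}
Start at $P=P_k$. As long as $Q_{k/\Lambda(P)}(P)$ contains a point where $\Lambda>2\Lambda(P)$, move to that point. The process stops because $\Lambda$ is bounded, and the radii add up to at most $2k/\Lambda(P_k)$. Lemma \ref{Lcomp} applies, and $\Lambda_V(0,0)=1$.
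\end{proof}

The geometry that we need is classical \cite{PT}. Let $G\subset O(n)$ be compact, with Lie algebra $\mathfrak g$ and principal orbits of codimension two. Let $\Sigma$ be the normal plane to a principal orbit at one of its points $y_0$.

\begin{lemma}\label{Lgeo}
There are an orthogonal decomposition $\Sigma^\perp=\bigoplus_\alpha E_\alpha$, with $m_\alpha=\dim E_\alpha\geq1$, and pairwise independent forms $\ell_\alpha=\langle\xi_\alpha,\cdot\rangle$ on $\Sigma$, with $|\xi_\alpha|=1$, that have the following properties.
\begin{enumerate}
\item[(i)] For $e\in E_\alpha$ there is $X_e\in\mathfrak g$ with $X_ey=\ell_\alpha(y)e$ for all $y\in\Sigma$. The tangent space of $Gy$ at $y$ is the sum of the $E_\alpha$ with $\ell_\alpha(y)\ne0$.
\item[(ii)] The group $G_\alpha$ that fixes the line $\{\ell_\alpha=0\}$ pointwise is transitive on the unit sphere of $\R\xi_\alpha\oplus E_\alpha$. One of its elements induces on $\Sigma$ the reflection in this line. This reflection permutes the lines and preserves the $m_\beta$.
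\item[(iii)] The distance from a point of $\Sigma$ to an orbit is attained at a point of $\Sigma$.
\item[(iv)] The function $\mu=\prod|\ell_\alpha|^{m_\alpha}$ extends to an invariant function. For invariant $h\ge0$ and Borel $D\subset\Sigma$, the integrals $\int_{GD}h\,dx$ and $\int_Dh\mu\,dy$ are comparable, with constants depending only on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\in\mathfrak g$, the skew form $\langle Xy,y'\rangle$ on the plane $\Sigma\ni y_0$ vanishes when $y=y_0$, so it is zero. The stabilizer of $y_0$ fixes $\Sigma$. Hence $A_y(Xy_0)=Xy$ defines operators $A_y$ on $\Sigma^\perp=\mathfrak gy_0$, linear in $y\in\Sigma$. They are symmetric because $\langle[X,Y]y,y_0\rangle=0$. They commute because $A_{y_0}=I$ and $\dim\Sigma=2$. Diagonalizing them gives (i).

The group $G_\alpha$ preserves the normal space $\Sigma\oplus E_\alpha$ at the nonzero points of its line. Since $X_e\xi_\alpha=e$, the orbit $G_\alpha\xi_\alpha$ is open in the sphere, so it is the whole sphere. An element sending $\xi_\alpha$ to $-\xi_\alpha$ gives the reflection. This proves (ii), since $m_\beta$ is the drop in orbit dimension on $\{\ell_\beta=0\}$.

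If $y\in\Sigma$ lies on no line and $x$ is nearest to $y$ in its orbit, then $x-y$ is normal to $Gy$ at $y$, so $x\in\Sigma$. Continuity gives (iii). Finally, (iv) is Weyl's integration formula \cite{PT}; by (i), the Jacobian of $(g,y)\mapsto gy$ is proportional to $\mu(y)$.
\end{proof}

\begin{lemma}\label{Llim}
Let $f_k$ be $G$-invariant fields and $g_k$ rigid motions such that $(g_k)_*f_k\to V$ in $\mathcal D'$. Let $y_k\in\Sigma$ lie on the orbit of $g_k^{-1}(0)$. Up to a rigid motion, $V$ is invariant under one of the following:
\begin{enumerate}
\item[(a)] $G$;
\item[(b)] some $G_\alpha$ and the translations along $\bigoplus_{\beta\ne\alpha}E_\beta$;
\item[(c)] the translations along $\Sigma^\perp$.
\end{enumerate}
If some $|\ell_\alpha(y_k)|\to\infty$, then \textup{(b)} or \textup{(c)} holds. If all of them tend to $\infty$, then \textup{(c)} holds.
\end{lemma}

\begin{proof}
After passing to a subsequence and rotating $V$, we may assume that $F_k=f_k(y_k+\cdot)\to V$ and that each $\ell_\alpha(y_k)$ converges or tends to $\pm\infty$. After translating $V$, we may assume that the convergent ones vanish.

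If two of them vanish, then $y_k=0$ and (a) holds. If $\ell_\alpha(y_k)=0$, then $F_k$ and $V$ are $G_\alpha$-invariant. If $|\ell_\beta(y_k)|\to\infty$ and $e\in E_\beta$, invariance gives
\[
(\ell_\beta(y_k)e+X_ex)\cdot\nabla F_k=X_eF_k .
\]
Dividing by $\ell_\beta(y_k)$, we get $e\cdot\nabla V=0$.
\end{proof}

\begin{lemma}\label{Lred}
Let $U\in\cA$ be invariant under the translations along a subspace $T$. Its component in $T^\perp$ belongs to the class $\cA$ of $T^\perp$, and $U=0$ if this component vanishes. In particular, $U=0$ if $\dim T^\perp=2$.
\end{lemma}

\begin{proof}
The component solves (NSI) on $T^\perp$, and we replace $\theta$ by its marginal. If the component vanishes, then $U\cdot\nabla U=0$. So $U$ is a bounded ancient solution of the heat equation, hence constant, hence zero. The last assertion follows from (F3).
\end{proof}

In the last lemma, $Y$ is $\R^2$ or $\R^2\times(\R/\mathbb Z)$. For $P=(y,t)$, let $\cQ_R(P)$ be the set of $(y',t')$ such that $t-R^2\le t'\le t$ and the $\R^2$ components of $y$ and $y'$ are at distance at most $R$. Put $\cQ_R=\cQ_R(0,0)$.

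\begin{lemma}\label{Lcount}
Let $\Lambda\ge0$ be bounded and continuous on $Y\times]-\infty,0]$. Let $\nu$ be a positive measure such that $N(R)=1+\nu(\cQ_R)\le CR^3$ for $R\ge1$. Suppose that, for some $K$,
\begin{equation}\label{leak}
\nu\big(\cQ_{K/\Lambda(P)}(P)\big)\ge1/K\qquad\text{whenever }\Lambda(P)>0 .
\end{equation}
Then
\begin{equation}\label{weak}
\iint_{\cQ_R}\Lambda^j\le CR^{4-j}N(2R)^{j/4}\qquad(j=2,3).
\end{equation}
If moreover
\begin{equation}\label{sub}
N(R)\le CN(4R)^{1/4}\sum_{i\ge1}2^{-5i/3}N(2^iR)^{1/2}\qquad(R\ge1),
\end{equation}
then $\Lambda$ vanishes for all sufficiently negative times.
\end{lemma}

\begin{proof}
Let $\gamma\ge K/R$ and $E_\gamma=\cQ_R\cap\{\Lambda>\gamma\}$. For $P\in E_\gamma$, the cylinder $\cQ_{K/\gamma}(P)$ lies in $\cQ_{2R}$ and has $\nu$-measure at least $1/K$. Integrating in $P$ and using Fubini's theorem, we get
\[
|E_\gamma|\le\pi K^5\gamma^{-4}N(2R).
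\]
For $\gamma_0\ge K/R$, the integral in \eqref{weak} is therefore at most $CR^4\gamma_0^j+CN(2R)\gamma_0^{j-4}$. The choice $\gamma_0=KN(2R)^{1/4}/R$ gives \eqref{weak}.

Let $S_a=\sup_{R\ge1}R^{-a}N(R)$, so that $S_3<\infty$. For $0<a\le3$, \eqref{sub} gives $S_{3a/4}\le C_1S_a^{3/4}$ with $C_1$ independent of $a$. Iterating, we find $N(R)\le C_1^4$ for all $R$. Hence $\nu$ is finite, and $\nu(\{t\le-\tau\})<1/K$ for large $\tau$. By \eqref{leak}, $\Lambda=0$ for $t\le-\tau$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $U\in\cA$. By (F1), we may assume that $U$ has the given symmetry at all times. The proof has six steps: the first three treat type (I), the next two type (II), and the last one the remaining groups in $\R^3$.

\medskip\noindent\emph{Step 1: the measure $\nu$.}
Let $G$ be of type (I). On $\Sigma$, the field $U$ is fixed by the stabilizer of $y_0$, so it is tangent to $\Sigma$. In Steps 1--3, the operators $\nabla$, $\dv$ and $\Delta$ applied to objects on $\Sigma$ are those of the plane. Put
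\[
\omega=\partial_1U_2-\partial_2U_1,\qquad b=\sum_\alpha m_\alpha\frac{\xi_\alpha}{\ell_\alpha}.
\]

For $e\in E_\alpha$, invariance gives $\ell_\alpha(y)\,\partial_eU=X_eU=\ell_\alpha(U)e$ at $y\in\Sigma$. Hence $\dv U=-b\cdot U$, and at the points of $\Sigma$ the form $\Omega$ is $\omega$ times the area form of $\Sigma$. For a unit vector $e\in E_\alpha$, the projection of $X_ee$ on $\Sigma$ is $-\xi_\alpha$. The invariance of $\Omega$ thus gives $\ell_\alpha(\partial_e\Omega)(e,c)=\Omega(\xi_\alpha,c)$ for $c\in\Sigma$. Summing over $e$, we obtain
\begin{equation}\label{lap}
\Delta_{\R^n}U=(\nabla\omega+b\omega)^\perp,\qquad\text{so that}\qquad|b\omega|\le C|\nabla^2U|,
\end{equation}
where $(a_1,a_2)^\perp=(-a_2,a_1)$. We restrict the Navier--Stokes equations to $\Sigma$ and take the planar curl:
\begin{equation}\label{vort}
\partial_t\omega+\dv\big((U-b)\omega\big)=\Delta\omega .
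\end{equation}
By Lemma \ref{Lgeo}(ii), $\omega$ is odd across each line, so $b\omega$ is smooth.

Let $F=F(\omega)=\sqrt{\omega^2+\delta^2}-\delta$. Then $bF$ is smooth, and
\[
\partial_tF+\dv\big((U-b)F\big)-\Delta F=-F''|\nabla\omega|^2+(F-\omega F')\Big(\dv U+\sum_\alpha\frac{m_\alpha}{\ell_\alpha^2}\Big).
\]
Since $-\delta\le F-\omega F'\le0$, the right side is at most $\delta|\dv U|$. Letting $\delta\to0$, we see that
\begin{equation}\label{nu}
\nu=\Delta|\omega|-\partial_t|\omega|-\dv\big((U-b)|\omega|\big)
\end{equation}
is a positive measure on $\Sigma\times]-\infty,0[$. Its mass is invariant under the Navier--Stokes scaling.

\medskip\noindent\emph{Step 2: the lower bound \eqref{leak} holds on $Y=\Sigma$.}
Suppose not. Then there are points $P_k\in\Sigma\times]-\infty,0]$ with $\nu(\cQ_{2k/\Lambda(P_k)}(P_k))\to0$. We apply Lemma \ref{Lzoom}. By Lemma \ref{Lgeo}(iii) and the invariance of $\Lambda$, we may take $x_k\in\Sigma$.

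Along a subsequence, each rescaled line converges or leaves every compact set. The limit $V\ne0$ is tangent to $\Sigma$, and its restriction to $\Sigma$ is symmetric under the reflections in the surviving lines. Its planar vorticity, still denoted by $\omega$, solves \eqref{vort} with $V$ in place of $U$ and with $b$ summed over the surviving lines.

By \eqref{lap}, the rescaled fields $b_k|\omega_k|$ are locally bounded, and they converge almost everywhere. Hence the distribution \eqref{nu} attached to $V$ is the limit of the rescaled measures, and so it is zero. We claim that $\omega=0$.

If no line survives, then $V|_\Sigma$ is divergence-free and is a bounded ancient weak solution in the plane. The claim follows from (F3).

Suppose that some line survives, and that $\omega\neq0$ at a point $(y_1,t_1)$ with $t_1<0$. Let $\mathcal C$ be the component of the complement of the lines that contains $y_1$. In $\mathcal C$, the function $|\omega|$ is a nonnegative solution of a parabolic equation with smooth coefficients. By the strong maximum principle, it is positive on $\mathcal C\times I$ for some open interval $I\ni t_1$. We may assume that $\omega>0$ there.

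Choose a point of $\partial\mathcal C$ that lies on only one line, of multiplicity $m$. Take Cartesian coordinates $(r,z)$ near it in which the line is $\{r=0\}$ and $r>0$ in $\mathcal C$. Write $\omega=rw$ and $V-b=v-me_r/r$. Then $w$ is smooth, even in $r$ and positive for $r\ne0$. The field $v$ is smooth, and $v_r$ is odd in $r$. Equation \eqref{vort} becomes
\[
\partial_tw=\partial_r^2w+\frac{m+2}r\,\partial_rw+\partial_z^2w-v\cdot\nabla w-\Big(\dv v+\frac{v_r}r\Big)w .
\]
If $r$ is viewed as the radius in $\R^{m+3}$, this is a parabolic equation with bounded coefficients. The strong maximum principle gives $w>0$ on $\{r=0\}$ too. But $|\omega|=|r|w$, so locally \eqref{nu} equals $2(m+1)w\,\delta_{r=0}$, which is not zero. This proves the claim.

By Lemma \ref{Lgeo}(iii), the full vorticity of $U_k$ on a ball $B(0,R)$ is bounded by a constant times the maximum of $|\omega_k|$ on $\Sigma\cap\bar B(0,R)$. So $V$ is irrotational, and (F2) gives $V=0$, a contradiction.

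\medskip\noindent\emph{Step 3: conclusion for type \textup{(I)}.}
We test \eqref{nu} against a standard cut-off that equals $1$ on $\cQ_R$ and is supported in $\cQ_{2R}$. The boundary term at $t=0$ has the favourable sign. By \eqref{lap}, $|\omega|\le C\Lambda^2$ and $|U-b||\omega|\le C\Lambda^3$. Hence
\[
\nu(\cQ_R)\le C\iint_{\cQ_{2R}}\Big(\frac{\Lambda^2}{R^2}+\frac{\Lambda^3}R\Big).
\]
As $\Lambda$ is bounded, $N(R)\le CR^3$ for $R\ge1$. Then \eqref{weak} gives $N(R)\le CN(4R)^{3/4}$, which implies \eqref{sub}. By Lemma \ref{Lcount}, $U$ vanishes on $\Sigma$ at early times, and hence on $\R^n$ at those times. By (F2), $U=0$.

\medskip\noindent\emph{Step 4: a pointwise bound for type \textup{(II)}.}
Steps 4 and 5 are carried out first for $q=1$, in all dimensions, and then for $q\ge2$. Note that in case (b) of Lemma \ref{Llim}, the group $G_\alpha$ acts on $\Sigma\oplus E_\alpha$ as a group of type (II) with $q=1$. Once $q=1$ is settled, Lemma \ref{Lred} therefore shows the following.
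\begin{itemize}
\item[(F4)] No nonzero element of $\cA$ has the symmetry (b) or (c).
\end{itemize}
For (c), this is already contained in Lemma \ref{Lred}.

Write $x=(x^1,x^2)\in\R^p\times\R^q$ and $r=|x^1|$. We claim that
\begin{equation}\label{point}
r|U|\le C .
\end{equation}
Otherwise there are points $P_k$ with $r(P_k)\Lambda(P_k)\ge4k$. The points of Lemma \ref{Lzoom} then satisfy $r(P_k')/\lambda_k\ge2k$. We apply Lemma \ref{Llim} to the nonzero limit $V$ at time $0$, and use (F1). If $q=1$, there is only one line, so $V$ has the symmetry (c). If $q\ge2$, it has the symmetry (b) or (c). Both cases are impossible.

\medskip\noindent\emph{Step 5: the swirl vanishes.}
Let $U^1$ be the component of $U$ in $\R^p$, let $e_r=x^1/r$, and let $\tau=U^1-(U^1\cdot e_r)e_r$. For $i,j\le p$, put
\[
L_{ij}=x_iU_j-x_jU_i,\qquad W=\tfrac12\sum L_{ij}^2=r^2|\tau|^2 .
\]
The pressure and the function $U\cdot x^1$ are invariant, so they are radial in $x^1$. The first fact gives
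\[
(\partial_t+U\cdot\nabla-\Delta)L_{ij}=-2\Omega_{ij}.
\]
The second gives $(\tau\cdot\nabla U)\cdot x^1=-|\tau|^2$, and hence
\[
\sum L_{ij}\Omega_{ij}=2\Omega(x^1,\tau)=r\,\partial_r|\tau|^2+2|\tau|^2=\frac{\partial_rW}r .
\]
If $e\in\R^p$ is a unit vector orthogonal to $x^1$ and $\tau$, the component of $\partial_eL$ in the plane of $e$ and $\tau$ is $e\wedge\tau$. Thus $\sum|\nabla L_{ij}|^2\ge2(p-2)W/r^2$. With $a=U+2e_r/r$, we obtain
\begin{equation}\label{W}
\partial_tW+a\cdot\nabla W-\Delta W+\frac{2(p-2)}{r^2}W\le0\qquad(r>0).
\end{equation}
Here $2(p-2)/r^2=\dv a$, and $aW$ is locally Lipschitz on $\R^n$. Hence
\begin{equation}\label{Wd}
\partial_tW+\dv(aW)-\Delta W\le0\qquad\text{in }\mathcal D'(\R^n\times]-\infty,0[).
\end{equation}

By \eqref{point}, $A=\sup W$ is finite. Suppose that $A>0$. By rescaling and translating in $(x^2,t)$, we obtain pairs $(U_k,W_k)$ that satisfy \eqref{point}, \eqref{W} and \eqref{Wd}, with $0\le W_k\le A$ and $W_k(x_k^1,0,0)\to A$ for some unit vectors $x_k^1$.

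The functions $A-W_k$ are nonnegative supersolutions of $\partial_t+a_k\cdot\nabla-\Delta$ in the connected set $\{r>0\}$. Their drifts are locally bounded there, uniformly in $k$. The weak Harnack inequality \cite{Lie} bounds a small power average of such a function on a cylinder by its infimum on a later cylinder. Applying it along chains of cylinders, we find that $W_k\to A$ locally in measure on $\{r>0,\ t<0\}$.

Let $\varphi\ge0$ be a nonzero test function supported in $\{t<0\}$, radial and nonincreasing in $x^1$. By \eqref{Wd},
\[
0\le\iint W_k\Big(\partial_t\varphi+\Delta\varphi+U_k\cdot\nabla\varphi+\frac2r\,\partial_r\varphi\Big).
\]
Since $|U_k|\le C/r\in L^1_{\rm loc}$, we may replace $W_k$ by $A$ up to an error that tends to $0$. The first three terms then integrate to $0$, and the last one is strictly negative. This contradiction shows that $\tau=0$.

If $q\ge2$, Steps 4 and 5 apply to $x^2$ as well. So $U$ is invariant under $O(p)\times O(q)$, or under $O(p)$ if $q=1$. These groups are of type (I), and Step 3 gives $U=0$.

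\medskip\noindent\emph{Step 6: translations and screw motions in $\R^3$.}
Rotations about an axis form a group of type (II). Every other one-parameter group contains a nonzero translation. So we may assume that $U$ has period $1$ in $x_3$. We apply Lemma \ref{Lcount} with $Y=\R^2\times(\R/\mathbb Z)$ and $\nu=|\nabla U|^2\,dx\,dt$.

If \eqref{leak} failed, Lemma \ref{Lzoom} would give scales $\lambda_k\ge1/\sup\Lambda$ such that, for every $R$,
\[
\iint_{Q_R}|\nabla U_k|^2\le\frac{2R\lambda_k+1}{\lambda_k}\,\nu\big(\cQ_{R\lambda_k}(P_k')\big)\longrightarrow0 .
\]
Then $\nabla V=0$, which contradicts (F2). So \eqref{leak} holds.

The pressure $\Pi=\sum R_iR_j(U_iU_j)$ is bounded in $BMO$. Its gradient is periodic, so $\Pi$ is periodic too. For any function $c(t)$, the local energy identity gives
\[
\nu(\cQ_R)\le C\iint_{\cQ_{2R}}\Big(\frac{|U|^2}{R^2}+\frac{|U|^3}R+\frac{|\Pi-c||U|}R\Big).
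\]
In particular, $N(R)\le CR^3$ for $R\ge1$, and \eqref{weak} is available.

For a ball $B$, split $U_iU_j$ into its parts inside and outside $2B$. With a suitable constant $c$, the Calder\'on--Zygmund estimate and the decay of the kernel give
\[
\Big(\frac1{|B|}\int_B|\Pi-c|^{3/2}\Big)^{2/3}\le C\sum_{i\ge1}2^{-i}\Big(\frac1{|2^iB|}\int_{2^iB}|U|^3\Big)^{2/3}.
\]
For radii at least $1$, periodicity allows us to replace balls by cylinders, at the cost of doubling the radius. Integrating in time and using \eqref{weak}, we get
\[
\|\Pi-c\|_{L^{3/2}(\cQ_{2R})}\le C\sum_{i\ge1}2^{-7i/3}\|U\|^2_{L^3(\cQ_{2^iR})}\le CR^{2/3}\sum_{i\ge1}2^{-5i/3}N(2^iR)^{1/2}.
\]
H\"older's inequality and \eqref{weak} now yield \eqref{sub}. By Lemma \ref{Lcount} and (F2), $U=0$. \qed

\section{Proof of Theorem \ref{T1}}

Suppose that the theorem fails for some $M$. For each $k$, there are then a solution $u^k$ with finite maximal time $T_k$ and a field $\psi_k$, which we may take in the Schwartz class, such that for all $t$ close to $T_k$,
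\[
u^k(t)=\psi_k+f_k(t)+e_k(t),\qquad f_k(t)\in\cS,\quad\|f_k(t)\|_\B\le M,\quad\|e_k(t)\|_\B\le1/k .
\]
Since $\|u^k(t)\|_\infty$ is unbounded, there are points $(x_k,t_k)$, with $t_k$ as close to $T_k$ as we wish, such that $\lambda_k=1/|u^k(x_k,t_k)|$ is as small as we wish and $|u^k|\le2/\lambda_k$ on $\R^n\times[T_k/2,t_k]$. We require that $k\lambda_k(1+\|\psi_k\|_\infty)\le1$. We also require that the decomposition and the bound on $u^k$ hold on $[t_k-k^2\lambda_k^2,t_k]$.

The solutions
\[
u_k(x,t)=\lambda_ku^k(x_k+\lambda_kx,\,t_k+\lambda_k^2t)
\]
satisfy $|u_k|\le2$ and $[u_k(t)]_k\le C(M+1)$ for $-k^2\le t\le0$. By Lemma \ref{Lcomp}, a subsequence converges to some $U\in\cA$ with $|U(0,0)|=1$.

Rescaling by a factor $\lambda_k\le1$ does not increase the norm of $\B$. So the rescaled fields $e_k(t_k)$ tend to $0$ in $\mathcal D'$, and the rescaled $\psi_k$ tend to $0$ uniformly. Hence $U(0)$ is the limit in $\mathcal D'$ of the rescaled $f_k(t_k)$, which belong to $\cS$.

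If $\cS$ is attached to an admissible group, Lemma \ref{Llim} and (F1) show that $U$ has one of the symmetries (a), (b), (c). Theorem \ref{T2}, which was proved in the class $\cA$, and (F4) give $U=0$.

In the other case, each rescaled field commutes with a Killing field $X_k$ of $\R^3$, which we normalize in the six-dimensional space of such fields. A subsequence of the $X_k$ converges to a Killing field $X\ne0$ that commutes with $U(0)$. So $U(0)\in\cS$, and again $U=0$.

Both conclusions contradict $|U(0,0)|=1$. \qed

\section{Proof of Theorem \ref{T3}}

Let $G$ be of type (I). By Corollary \ref{C1}, it suffices to bound $\|u(t)\|_\B$ near a finite $T^*$. We do this in three steps. For $y\in\Sigma$, put
\[
D_R(y)=\Sigma\cap\bar B(y,R),\qquad\mu_R(y)=\prod_\alpha(|\ell_\alpha(y)|+R)^{m_\alpha},
\]
and recall that $\sum m_\alpha=n-2$.

\medskip\noindent\emph{Step 1: integrals over balls.}
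For every invariant $h\ge0$,
\begin{equation}\label{ball}
\int_{B(y,R)}h\,dx\le\frac{CR^{n-2}}{\mu_R(y)}\int_{D_R(y)}h\mu .
\end{equation}
To see this, let $\kappa_R(x)$ be the Haar probability that $gx\in B(y,R)$. The left side of \eqref{ball} equals $\int h\kappa_R\,dx$, and $\kappa_R$ vanishes outside $GD_R(y)$ by Lemma \ref{Lgeo}(iii). For $x,x'\in D_R(y)$ we have $\kappa_{3R}(x')\ge\kappa_R(x)$. Therefore, by Lemma \ref{Lgeo}(iv),
\[
|B(y,3R)|=\int\kappa_{3R}\ge\kappa_R(x)\,|GD_R(y)|\ge c\,\kappa_R(x)R^2\mu_R(y).
\]
So $\kappa_R\le CR^{n-2}/\mu_R(y)$, and Lemma \ref{Lgeo}(iv) gives \eqref{ball}.

\medskip\noindent\emph{Step 2: two estimates for the Biot--Savart law.}
Let $w$ be invariant, divergence-free and in $W^{j,1}(\R^n)$ for all $j$. Let $\zeta$ be its planar vorticity. We claim that, for every continuous invariant $g\ge0$,
\begin{equation}\label{BS}
\|w\|_\B\le C\|\zeta\|_{L^1(\Sigma)},\qquad\int_\Sigma|w|g\le C\|\zeta\|_{L^1(\Sigma)}\|g\|_{L^n(\R^n)} .
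\end{equation}

Since $\mu\le\mu_R(y)$ on $D_R(y)$, \eqref{ball} shows that the integral of the full vorticity $|\Omega_w|$ over any ball of radius $R$ is at most $CR^{n-2}\|\zeta\|_{L^1(\Sigma)}$. The kernel of $e^{s\Delta}\nabla\Delta^{-1}$ is bounded by $C(\sqrt s+|x|)^{1-n}$. A dyadic summation gives the first estimate.

Let $I$ denote convolution with $|x|^{1-n}$, so that $|w|\le CI|\Omega_w|$. By Lemma \ref{Lgeo}(iv) and the symmetry of $I$,
\[
\int_\Sigma|w|g\le C\int_{\R^n}|\Omega_w|\,I(g/\mu)\,dx\le C\int_\Sigma|\zeta|\,\mu\,I(g/\mu).
\]
As $(n-2)/(n-1)<1$, H\"older's inequality gives
\[
\int_{D_R(y)}\mu^{-1/(n-1)}\le CR^2\mu_R(y)^{-1/(n-1)},
\]
and then $\int_{D_R(y)}g\le C\|g\|_nR^{2-2/n}\mu_R(y)^{-1/n}$. Using \eqref{ball} and summing over dyadic $R$, we get
\[
\mu(y)I(g/\mu)(y)\le C\sum_R\frac{\mu(y)}{R\,\mu_R(y)}\int_{D_R(y)}g\le C\|g\|_n\sum_R\frac{\mu(y)}{\mu_R(y)}\Big(\frac{R^{n-2}}{\mu_R(y)}\Big)^{1/n}.
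\]
Let $d=\min_\alpha|\ell_\alpha(y)|$, which is positive for almost every $y$. The term of index $R$ in the last sum is at most $(R/d)^{1-2/n}$ if $R\le d$, and at most $d/R$ if $R\ge d$. The sum is therefore bounded, and \eqref{BS} follows.

\medskip\noindent\emph{Step 3: the a priori bound.}
Suppose that $T^*<\infty$. After a shift of time, $u_0\in W^{j,n}$ for all $j$. By density and averaging over $G$, we can choose an invariant divergence-free $w_0\in C_c^\infty$ such that $u_0-w_0$ is small in $\mathbf L^n$. The solution $v$ with datum $u_0-w_0$ is global \cite{Kat} and invariant. It is bounded in every $W^{j,n}$ on $[0,T^*]$.

The field $w=u-v$ solves a linear integral equation with datum $w_0$. Its coefficients $u$ and $v$ are bounded with all derivatives on $[0,T']$, for each $T'<T^*$. The kernel of $e^{t\Delta}\mathbb P\nabla$ has $L^1$ norm at most $C/\sqrt t$. Picard iteration therefore shows that $w$ is bounded in every $W^{j,1}(\R^n)$ on $[0,T']$. By the trace theorem, $w$ and its derivatives are bounded in $L^1(\Sigma)$ on this interval.

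Let $\zeta$ and $\eta$ be the planar vorticities of $w$ and $v$. Subtracting the equations \eqref{vort} for $u$ and $v$, we obtain on $\Sigma$
\[
\partial_t\zeta+\dv\big((u-b)\zeta\big)-\Delta\zeta=-\dv(w\eta)=-w\cdot\nabla\eta+(b\cdot w)\eta .
\]
By \eqref{lap}, the right side is at most $C|w||\nabla^2v|$ in absolute value, and $b\zeta\in L^1(\Sigma)$. We repeat the computation that led to \eqref{nu}, integrate over $\Sigma$, and use \eqref{BS} with $g=|\nabla^2v|$. This gives
\[
\|\zeta(t)\|_{L^1(\Sigma)}\le\|\zeta(0)\|_{L^1(\Sigma)}+C\int_0^t\|\nabla^2v(s)\|_n\,\|\zeta(s)\|_{L^1(\Sigma)}\,ds ,
\]
with $C$ depending only on $G$. By Gronwall's lemma, $\zeta$ is bounded in $L^1(\Sigma)$ on $[0,T^*[$. By \eqref{BS}, $u=v+w$ is then bounded in $\B$, which contradicts Corollary \ref{C1}. \qed

\end{document}
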